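# A stochastic Stefan problem in higher dimensions: interface noise restores existence under supercooling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add a Brownian term to the normal velocity of the interface in the two-phase Stefan problem in dimension $d\ge2$. Without noise the supercooled problem is ill-posed: there are data of any finite smoothness for which no solution with a graph interface exists. We prove that noise of any positive intensity removes this obstruction. Almost surely, a local solution exists from every Lipschitz graph with uniformly continuous gradient, whatever the sign and size of the temperature. Neither surface tension nor kinetic undercooling is used. The interface stays Lipschitz, it is $C^{1,\alpha}$ at almost every time, and the Stefan condition holds with equality. For monotone data in the melting regime the solution is pathwise unique.

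---

The Stefan problem couples heat conduction in two phases to the motion of the interface between them. If the liquid is colder than its freezing point and the dimension is at least two, short waves on the interface grow at a rate proportional to their frequency [27]. The initial value problem is then ill-posed, and a front can advance only from exceptionally smooth positions [7, 3]. The usual remedy changes the boundary condition, for instance by adding surface tension [25]. For the unmodified problem, Choi, Kim and Kim [3] constructed global weak solutions. Weak solutions may, however, nucleate ice inside the liquid, freeze fractal sets or propagate at infinite speed [4, 8]. Scaling limits of particle models satisfy the Stefan condition in general only as an inequality [28]. A well-posedness theory is available in one dimension [6].

Müller [26] proposed to perturb the law of motion of the interface itself by a Brownian motion. He solved the resulting problem in one dimension under Robin conditions, where the interface is driven by boundary values. He also noted that his method does not seem to reach the Stefan condition proper, in which the solution vanishes at the interface and its derivative gives the drift. In other work on stochastic Stefan problems the noise acts inside the phases [1, 17, 15], or is of transport type and one-dimensional [22].

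We treat the Stefan condition with Brownian noise in every dimension $d\ge2$, and show that the noise makes the supercooled problem solvable. Regularization by noise is known for linear equations of transport and weakly hyperbolic type [9, 2], and for many others. We know of no earlier result in which noise gives existence for a free boundary problem that is ill-posed in the sense of Hadamard.

The noise alternately dilates and erodes the solid. The smoothing effect of such operations goes back to Lasry and Lions [21]. It was developed for stochastic Hamilton–Jacobi equations by Gassiat and Gess [11] and by Lions and Souganidis [24], and we also use the finite speed of propagation of [12]. These works concern equations with a comparison principle, which the supercooled problem lacks. A second difficulty is that the heat flux through a Brownian boundary can be singular in time [20]. The boundary Hölder estimates of [19, 13] are too weak to control it. Our main new estimate, Proposition 4.2, shows that the time-integrated flux through any front close to the pure noise evolution is a continuous function, with Hölder exponent above $1/2$ in time. At small scales it is therefore weaker than the noise, whatever its sign.

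Section 1 contains the definitions and results, and Section 2 compares them with the deterministic supercooled problem. Section 3 studies the geometry of the front and Section 4 the heat flux. The theorems are proved in Section 5. Section 6 comments on the notion of solution, and the appendix collects facts on the pure noise evolution.

Throughout, $n=d-1\ge1$ and points of $\mathbb R^d$ are $X=(x,y)\in\mathbb R^n\times\mathbb R$. We write $\|\cdot\|$ for the supremum norm and put $H(q)=\sqrt{1+|q|^2}$. For $r\in\{2^{-k}:k\ge0\}$, a *cell of size $r$* is an interval $[jr^2,(j+1)r^2]$ with $j\in\mathbb N_0$. The family of these cells is $\mathcal I_r$. Constants $C$ are deterministic and may vary between occurrences.

## 1. The stochastic Stefan problem

Let $\eta_\pm>0$ and $\sigma\ge0$, let $B$ be a real Brownian motion, and put $z=\sigma B$. The liquid lies above the graph $y=h_t(x)$ and the solid lies below it. We denote by $v_\pm$ the temperature $v$ in the upper and lower phase, extended by zero. With $\nu$ the upward unit normal and $V$ the normal velocity, the problem is

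$$
\begin{aligned}
\partial_tv&=\eta_\pm\Delta v &&\text{for } \pm(y-h_t(x))>0,\\
v&=0 &&\text{for } y=h_t(x),\\
V&=\eta_-\partial_\nu v_--\eta_+\partial_\nu v_++\sigma\dot B &&\text{for } y=h_t(x).
\end{aligned}\tag{1.1}
$$

No sign is imposed on $v$. Other coefficients of the two normal derivatives can therefore be absorbed into the initial temperature. In terms of $h$, the last line reads

$$dh=d\Lambda+H(\nabla h)\circ dz,\tag{1.2}$$

where $\Lambda$ is the accumulated heat flux per unit of horizontal area. For $I=[s,t]$ we define the distribution $\Lambda_I=\Lambda_I^++\Lambda_I^-$ on $\mathbb R^n$ by the heat balance

$$
\langle\Lambda_I^\pm,\varphi\rangle=\int\big(v_\pm(t)-v_\pm(s)\big)\Phi\,dX-\eta_\pm\int_s^t\!\!\int v_\pm\Delta\Phi\,dX\,du.\tag{1.3}
$$

Here $\Phi\in C_c^\infty(\mathbb R^d)$ equals $\varphi(x)$ near the set swept by the interface during $I$. By the heat equation, the choice of $\Phi$ does not matter.

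We write $S_I=S_{s,t}$ for the solution operator of $dh=H(\nabla h)\circ dz$ in the pathwise viscosity sense of [23]. It is recalled in the appendix.

**Definition 1.1.** Fix a path $z$. A *solution* of (1.1) on $[0,T]$ is a pair of continuous functions $(h,v)$ with the prescribed initial values such that:

1. each $h_t$ is Lipschitz, and $v$ is bounded and satisfies the first two lines of (1.1);
2. $\Lambda_{[0,t]}(x)$ is a continuous function of $(t,x)$;
3. as $r\to0$,

$$\sum_{I=[s,t]\in\mathcal I_r,\ I\subset[0,T]}\|h_t-S_Ih_s-\Lambda_I\|\longrightarrow0.\tag{1.4}$$

**Assumption 1.2** (with parameters $L,\delta$). There is a function $\psi$ with Lipschitz gradient such that $\|\nabla\psi\|\le L$ and $\operatorname{Lip}(h_0-\psi)\le\delta$. The function $v_0$ is bounded, Lipschitz, and zero on the graph of $h_0$.

If $h_0$ is Lipschitz and $\nabla h_0$ is uniformly continuous, mollification gives such a $\psi$ with $L=\operatorname{Lip}h_0$ for every $\delta>0$.

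**Theorem 1.3.** *Let $\sigma>0$ and $L\ge0$. There are $\delta,\alpha>0$ and $\gamma>1/2$, depending only on $d,L,\sigma,\eta_\pm$, with the following property. Under Assumption 1.2 there is an almost surely positive random time $T_*$ such that, for almost every path, (1.1) has a solution on $[0,T_*]$. Moreover:*

1. *$\operatorname{Lip}(h_t-\psi)\le2\delta$ for every $t$, and $\nabla h_t$ is $\alpha$-Hölder for almost every $t$.*
2. *The sum in (1.4) is $O(r^\alpha)$, we have $\|\Lambda_I\|=O(|I|^\gamma)$, and*
$$\sup_{s<t}\frac{\|h_t-S_{s,t}h_s\|}{(t-s)^\gamma}<\infty.\tag{1.5}$$
3. *On a suitable filtered probability space on which $B$ is a Brownian motion, $h$ is the restriction to $[0,T_*]$ of an adapted process.*

**Theorem 1.4.** *Assume in addition that $v_0$ is nondecreasing in $y$. Then almost surely, for every $T\le T_*$, there is exactly one solution on $[0,T]$ satisfying (1.5). It is the restriction of a process adapted to the filtration of $B$.*

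**Remark 1.5.** Suppose that $\|v_0\|\le1$, $\operatorname{Lip}v_0\le\ell$ and $\operatorname{Lip}\nabla\psi\le\delta\ell$, where $\ell$ is a power of two. The scaling in Section 3 gives a time $T_*$ for which the law of $\ell^2T_*$ does not depend on the data or on $\ell$. Slowly varying data thus have long lifetimes with high probability.

**Remark 1.6.** The results are local in time and concern graphs. We do not claim uniqueness in the supercooled regime.

## 2. Application: supercooled liquids

Let $c>0$ and take

$$v_0(x,y)=-c\tanh\big((y-h_0(x))^+\big).\tag{2.1}$$

The solid is then at the freezing point and the liquid is supercooled. The next statement is a version of an observation in [7, 3]. We prove it for the notion of solution used here.

**Proposition 2.1.** *Let $\sigma=0$, let $h_0$ be Lipschitz and $C^3$, and let $v_0$ be given by (2.1). If (1.1) has a solution on some $[0,T]$ with $T>0$, then $h_0$ is $C^\infty$ on a dense open set.*

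*Proof.* Since $S_I$ is the identity, (1.4) gives $h_t=h_0+\Lambda_{[0,t]}$. The function $u=-v$ vanishes in the solid and is positive in the liquid. Hence $\mu=(\eta_+\Delta-\partial_t)u$ is a nonnegative measure on the space-time graph of $h$. By (1.3) its projection to the variables $(t,x)$ is $\partial_th$, so $h$ is nondecreasing in time. The measure $\partial_t\mathbf 1_{\{y<h\}}$ lives on the same graph and has the same projection, so it equals $\mu$. For $w=\eta_+\int_0^Tu\,dt$ we obtain

$$\Delta w=u(T)-u(0)+\mathbf 1_{\{h_0\le y<h_T\}}.$$

The open set $\{h_T>h_0\}$ is dense. Indeed, over a ball where the front does not move, Hopf's lemma would give $\mu\ne0$.

Work near a point of the initial front over this set. There $w$ is $C^1$, vanishes below the front, and solves $\Delta w=f:=1-c\tanh(y-h_0(x))$ above it. Thus $w=|\nabla w|=0$ on the front, and $w$ is $C^2$ up to the front by the Schauder estimates. In this situation the Kinderlehrer–Nirenberg theorem ([18], [10, Ch. 2, §1]) states that the front is $C^{m+1,1/2}$ whenever $f$ is positive and $C^{m,1/2}$, $m\ge1$. Since $f$ is as regular as $h_0$, induction on $m$ finishes the proof. ∎

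**Example 2.2.** Let $k\ge3$ and $h_0(x)=c\sum_{j\ge1}2^{-j(k+1/2)}\cos(2^jx_1)$. This function is $C^k$ and nowhere $C^{k+1}$. With (2.1), the deterministic problem has no solution in the sense of Definition 1.1, however small $c$ is. For every $\sigma>0$ the stochastic problem has one almost surely.

The following heuristic is not used in the proofs. The noise does not damp the linearization at a flat front, because $H(q)=1+O(|q|^2)$. A mode of frequency $k$ doubles in a time of order $1/k$, during which $z$ moves by about $\sigma k^{-1/2}$. Dilations and erosions of this size remove curvatures above $k^{1/2}/\sigma$. The slope of the mode should therefore saturate at order $k^{-1/2}/\sigma$, which is summable over dyadic $k$.

## 3. Admissible fronts

From now on $\sigma>0$. The scaling

$$(h,v,z)\mapsto\big(\ell h_{t/\ell^2}(x/\ell),\ v(t/\ell^2,X/\ell),\ \ell z_{t/\ell^2}\big),$$

with $\ell$ a power of two, preserves Definition 1.1 and the law of $z$. We may therefore assume, with $A=1\vee\|v_0\|$, that

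$$\operatorname{Lip}\nabla\psi\le\delta\le\tfrac14,\qquad |v_0(x,y)|\le A\min(1,|y-h_0(x)|).$$

We work on subintervals of $[0,1]$ and extend $z$ to negative times by $z_{-u}=z_{1+u}-z_1$.

### 3.1. A first bound on the temperature

Let $W$ be a Brownian motion in $\mathbb R^d$ with generator $\eta_+\Delta$, independent of $z$. We write $P_W,E_W$ when only $W$ is integrated. Given a continuous front $h$ and a point $X$ above the graph of $h_t$, let $G_u$ be the height of $X+W_u$ above the graph of $h_{t-u}$. The particle *survives* as long as $G_u>0$. The temperature associated with $h$ is

$$v(t,X)=E_W\big[v_0(X+W_t);\ \text{survival until time }t\big].\tag{3.1}$$

The lower phase is treated by reversing the signs of $y,h,\psi,z$ and replacing $\eta_+$ by $\eta_-$. We give all temperature estimates for the upper phase, and choose constants that work for both.

**Lemma 3.1.** *There is $\beta\in(0,1]$, depending only on $d,L,\sigma,\eta_\pm$, and an almost surely finite random constant $K$ with the following property. If $h$ starts from $h_0$ and*

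$$|h_t(x)-h_s(x')|\le(3L+4)\big(|x-x'|+\operatorname{osc}_{[s,t]}z+\sqrt{t-s}\big)\quad\text{for }s\le t,\tag{3.2}$$

*then $|v(t,x,y)|\le K|y-h_t(x)|^\beta$.*

*Proof.* Call $j$ good for $t$ if $\operatorname{osc}_{[t-4^{-j},t]}z\le M2^{-j}$. We claim that for a deterministic $M$, almost surely, for all large $k$ and all $t\in[0,1]$, at least half of the $j\in(k,2k]$ are good. This is a form of Krylov's square root law [19].

For fixed $t'$, the variables $\xi_i=2^i\operatorname{osc}\{z_{t'-2u}:4^{-i-1}\le u\le4^{-i}\}$ are i.i.d. with Gaussian tails. Moreover,

$$\sum_{k<j\le2k}2^j\operatorname{osc}_{[t'-2\cdot4^{-j},t']}z\le\sum_ic_i\xi_i,\qquad 0\le c_i\le2,\quad\sum_ic_i=2k.$$

For large $M$, the left side exceeds $Mk/2$ with probability at most $e^{-Mk/2}(\mathbb Ee^{2\xi_1})^k\le32^{-k}$. Apply the Borel–Cantelli lemma to $t'\in16^{-k}\mathbb Z\cap[0,1]$, and round $t$ up to such a point. This proves the claim.

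Let $0<G_0\le4^{-k}$ with $k$ large. If $t\le4^{-k}$, then $|v|\le AE_W|G_t|\le C2^{-k/2}$. Otherwise, survival forces $2^jW_{4^{-j}}$ to avoid the cone

$$O=\{(x,y):y<-1-(3L+4)(|x|+M+1)\}$$

for every good $j\in(k,2k]$. These variables form a stationary Gaussian Markov chain whose transition operator has norm $1/2$ on centered $L^2$ functions. On functions vanishing on $O$, each positive power of this operator therefore has norm at most $p=(1-\frac34P_W(W_1\in O))^{1/2}<1$. The survival probability is thus at most $p^{k/2-1}$. ∎

Under (3.2), formula (3.1) consequently gives the unique bounded continuous solution of the first two lines of (1.1).

### 3.2. Control of the slope

Set

$$\gamma_0=\tfrac12+\tfrac\beta4,\qquad\gamma=\tfrac12+\tfrac\beta3,\qquad\theta=\tfrac\beta{30},\qquad\text{so that}\quad 2\gamma_0(1-6\theta)\ge1+2\theta.$$

The numbers $\varepsilon\in(0,\theta/2]$ and $\delta$ will be fixed in Section 4. For any $r>0$ we write $\bar r=r^{1-\varepsilon}$.

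Let $T_*\le1$ be a positive random time such that Lemma A.3 applies to all intervals of length at most $T_*$. We shall decrease $T_*$ finitely many times. It will depend on $z$, $A$ and the constants, and never on the front.

**Definition 3.2.** A continuous front $h$ starting from $h_0$ is *admissible* on $[0,T]$, where $T\le T_*$, if each $h_t$ is Lipschitz and

$$\|h_t-S_{s,t}h_s\|\le(t-s)^{\gamma_0}\qquad\text{for }0\le s\le t\le T.$$

The next lemma turns this bound in the supremum norm into a gradient bound. Write $[f]=\operatorname{Lip}(f-\psi)$. Applying Lemma A.3 to $f$ and a translate of $f$ gives

$$[S_If]\le[f]+\bar r\qquad\text{if }|I|\le r^2\le T_*.\tag{3.3}$$

**Lemma 3.3.** *For small $T_*$, every admissible front satisfies $[h_t]\le2\delta$ and (3.2). If $|q-\nabla\psi(x)|\le4\delta$, $|x'-x|\le1$ and $s\le t$, then*

$$\big|h_s(x')-h_t(x)-q\cdot(x'-x)-H(q)(z_s-z_t)\big|\le21\delta\big(|x'-x|+\operatorname{osc}_{[s,t]}z+\sqrt{t-s}\big).\tag{3.4}$$

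*Proof.* *Step I.* Let $D_{\pm a}$ be the dilation and erosion defined in the appendix, with $0<a\le1$. Let $f$ be Lipschitz, $[g]\le1$ and $\|f-g\|\le\vartheta^2a$. We claim that, for $\vartheta$ small in terms of $L$,

$$[D_{\pm a}f]\le[g]+a+C\vartheta.\tag{3.5}$$

By symmetry it suffices to treat $D_a$. At a point $x$ of differentiability we have

$$\nabla D_af(x)=\pi(w):=\frac{w}{\sqrt{1-|w|^2}},$$

where $w$ is a maximizer in the definition of $D_af(x)$. This $w$ maximizes $F(w)=g(x+aw)/a+\sqrt{1-|w|^2}$ up to an error $2\vartheta^2$.

Let $w'$ maximize $F-\vartheta|\cdot-w|$ over the closed unit ball. Then $|w'-w|\le2\vartheta$. The point $w'$ is interior, and the first order condition gives $|\pi(w')-\nabla\psi(x)|\le[g]+a+\vartheta$. In particular $|\pi(w')|\le L+3$. Hence $|\pi(w)-\pi(w')|\le C\vartheta$, which proves (3.5).

*Step II.* Put $t_j=(1-2^{-j})t$, $I_j=[t_j,t_{j+1}]$ and $r_j^2=|I_j|$. Define $g_0=h_0$ and $g_{j+1}=S_{I_j}h_{t_j}$. By admissibility, $\|h_{t_j}-g_j\|\le(2r_j^2)^{\gamma_0}$.

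Split $I_j$ at a minimum point and a maximum point of $z$. By Lemma A.1(b), the flow on the middle part is $D_{\pm a}$ with $a=\operatorname{osc}_{I_j}z\in[r_j^{1+\varepsilon},\bar r_j]$. On the first part, evolve both $h_{t_j}$ and $g_j$; their distance does not increase, and (3.3) applies to $g_j$. Use (3.5) on the middle part and (3.3) on the last. As long as $[g_j]\le\frac12$, this gives

$$[g_{j+1}]\le[g_j]+3\bar r_j+Cr_j^{\gamma_0-(1+\varepsilon)/2}.$$

The last exponent is positive, so the increments sum to at most $\delta$ when $T_*$ is small. Since $g_j\to h_t$, we get $[h_t]\le2\delta$.

*Step III.* Admissibility and Lemma A.1(c), used with a constant function, now give (3.2). On $B(x,1)$ the function $x'\mapsto h_s(x')-q\cdot x'$ is $7\delta$-Lipschitz. The same lemma, used with an affine function of slope $q$, gives

$$|h_t(x)-h_s(x)-H(q)(z_t-z_s)|\le21\delta\operatorname{osc}_{[s,t]}z+(t-s)^{\gamma_0}.$$

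This implies (3.4) for small $T_*$. ∎

### 3.3. Zigzags

Put $c_L=(L+2)^3$, $A_1=10c_L+3$ and $A_2=c_L(A_1+12)$. Let $\zeta$ be the piecewise linear function on $[0,2]$ with $\zeta(0)=0$, $\zeta(1)=A_1$ and $\zeta(2)=-A_2$. We say that $z$ has a *zigzag of size $\rho$ at $t$* if

$$|z_{t-\rho^2u}-z_t-\rho\zeta(u)|\le\rho\qquad\text{for all }u\in[0,2].$$

**Lemma 3.4.** *Suppose there is such a zigzag and $s_0\in[t-\rho^2/A_1,t]$. Then $\|\nabla^2S_{t-2\rho^2,s_0}f\|\le1/\rho$ for every $(L+1)$-Lipschitz function $f$.*

*Proof.* Let $s_2$ maximize $z$ on $[t-2\rho^2,s_0]$. Let $s_1$ and $s_3$ minimize $z$ on $[t-2\rho^2,s_2]$ and on $[s_2,s_0]$ respectively. The zigzag condition gives

$$a_1:=z_{s_2}-z_{s_1}\ge A_2\rho,\qquad a_2:=z_{s_2}-z_{s_3}\in[(A_1-3)\rho,(A_1+2)\rho],\qquad\operatorname{osc}_{[s_3,s_0]}z\le5\rho.$$

By Lemma A.1(b), $S_{s_1,s_3}=D_{-a_2}D_{a_1}$. By Lemma A.2(a) and (b), the function reached at time $s_3$ is semiconcave with constant $c_L/a_2$ and semiconvex with constant $(a_1/c_L-a_2)^{-1}$. Both constants are at most $1/(10\rho)$. Parts (c) and (b) of that lemma bound the Hessian at time $s_0$ by $1/(5\rho)$. ∎

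## 4. The heat flux through a Brownian front

The signed distance from a heat particle to a plane moving with the noise is a Brownian motion, provided we average over both the particle and the noise. We use this fact to bound the temperature by functionals of $z$ that do not depend on the front.

### 4.1. Survival probabilities

Fix $t$ and write $\hat z_u=z_{t-u}-z_t$. Let $W^1,\dots,W^d$ be the coordinates of $W$ in an orthonormal frame. Put

$$Y=W^d-\hat z,\qquad\Xi_u=\max_{s\le u}\big(|W_s|+|\hat z_s|+\sqrt s\big),\qquad\tau(b)=\inf\{u:\Xi_u\ge b\}\le b^2.$$

Consider the events

$$
\begin{aligned}
\mathcal A(a,b)&=\{Y_u\ge-a-63\delta\,\Xi_u\text{ for all }u\le\tau(b)\},\\
\mathcal N(b_1,b_2)&=\{\text{no zigzag at }t\text{ has size in }[b_1,b_2]\}\cup\{W^1_u<b_1\text{ for all }u\le\tau(b_2)\}.
\end{aligned}
$$

The event $\mathcal A(a,b)$ is certain when $b\le a$.

**Lemma 4.1.** *There is $\kappa\in(0,1]$, depending only on $d,L,\sigma,\eta_\pm$, with the following property. For every $\varepsilon\in(0,\frac12)$ there are $\delta>0$ and $C$ such that, for $0<a\le b_1\le b_2\le b$,*

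$$\mathbb P(\mathcal A(a,b))\le C\Big(\frac ab\Big)^{1-\varepsilon},\qquad\mathbb P\big(\mathcal A(a,b)\cap\mathcal N(b_1,b_2)\big)\le C\Big(\frac ab\Big)^{1-\varepsilon}\Big(\frac{b_1}{b_2}\Big)^\kappa.$$

*Proof.* *Step I.* Let $\mathcal B(y,k)=\{Y>-y\text{ on }[0,\tau(k)]\}$, and let $\varsigma$ be the time at which $Y$ hits $-y$. By Doob's inequality and the bound $\mathbb P(\varsigma>u)\le Cy/\sqrt u$,

$$\mathbb P(\mathcal B(y,k))\le k^{-2}\,\mathbb E\,\Xi_{\varsigma\wedge k^2}^2\le Ck^{-2}\,\mathbb E[\varsigma\wedge k^2]\le Cy/k.\tag{4.1}$$

*Step II.* Let $\mathcal G_s$ be the event that $\max_{[0,s]}W^1\ge2$ and that

$$\sup_{u\le2}|\hat z_{\rho^2u}-\rho\zeta(u)|\le\rho/2\quad\text{for some }\rho\in\big[4+\operatorname{Lip}\zeta,\ \sqrt{s/2}\,\big].$$

Let $\mathbb Q$ be the Doob transform with density $\frac14(4+Y_s)\mathbf 1\{Y>-4\text{ on }[0,s]\}$ up to time $s$. We can write $\hat z=Z-c_1Y$, where $Z$ is a nondegenerate Brownian motion independent of $Y$. Under $\mathbb Q$, the processes $Z$ and $W^1$ keep their law, and $4+Y$ is the modulus of an independent three-dimensional Brownian motion.

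Brownian scaling is ergodic and Wiener measure has full support. Hence, $\mathbb Q$-almost surely, there are arbitrarily large scales at which the rescaled $Y$ is as close as we wish to $0$ and the rescaled $Z$ is as close as we wish to $\zeta$. Also, $W^1$ eventually reaches $2$. Thus $\mathbb Q(\mathcal G_s)\to1$.

Put $\mathcal B'(k)=\mathcal B(4,k-1)\setminus(\mathcal G_s\cap\{\Xi_s<k/2\})$. The Markov property at time $s$ and (4.1) give, for $k\ge4$,

$$\mathbb P(\mathcal B'(k))\le\mathbb P(\Xi_s\ge k/2)+Ck^{-1}\mathbb Q(\mathcal G_s^c).$$

Choose first $s$ and then $k_1$ so that $\mathbb P(\mathcal B'(k_1))\le1/(2k_1)=:k_1^{-1-\kappa}$. Given $\varepsilon$, use (4.1) to choose $k_2$ with $\mathbb P(\mathcal B(4,k_2-1))\le k_2^{-1+\varepsilon}$. Take $63\delta\le1/(k_1\vee k_2)$.

*Step III.* Let $k\in\{k_1,k_2\}$ and $[c,kc]\subset[a,b]$. Restart $(W,\hat z)$ at $\tau(c)$, rescale space by $c$ and time by $c^2$, and mark the new objects with a tilde. Since $\Xi_{\tau(c)+c^2u}\le c+c\tilde\Xi_u$, the time corresponding to $\tilde\tau(k-1)$ is at most $\tau(kc)$.

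On $\mathcal A(a,b)$ we have $\tilde Y\ge-2-63\delta k>-4$ up to that time. So $\tilde{\mathcal B}(4,k-1)$ occurs.

Suppose also that $[c,kc]\subset[b_1,b_2]$. On $\tilde{\mathcal G}_s\cap\{\tilde\Xi_s<k/2\}$, the process $W^1$ reaches $c$ before $\tau(kc)$. Moreover, $z$ has a zigzag of size $c\rho\in[c,kc]$, because restarting adds at most $1+\operatorname{Lip}\zeta/\rho\le\rho/2$ to the rescaled error. Hence $\tilde{\mathcal B}'(k)$ occurs on $\mathcal A(a,b)\cap\mathcal N(b_1,b_2)$.

For the first estimate, fill $[a,b]$ with consecutive blocks $[c,k_2c]$. For the second, use blocks of ratio $k_1$ in $[b_1,b_2]$ and of ratio $k_2$ elsewhere. By the strong Markov property the block probabilities multiply. The incomplete blocks cost a constant factor. ∎

We now fix

$$\alpha=\kappa\theta/4,\qquad\varepsilon=\alpha\beta/100,$$

and take $\delta$ from Lemma 4.1. Define

$$\Theta_t(a,b)=P_W(\mathcal A(a,b)),\qquad U_t(a)=\int_0^1\Theta_t(a,b)\,db,$$

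$$U_t(a;b_1,b_2)=\int_0^1P_W\big(\mathcal A(a,b\vee b_2)\cap\mathcal N(b_1,b_2)\big)\,db.$$

These are functionals of $\hat z$. By rotation invariance they do not depend on the frame, which may therefore be chosen in terms of $z$ and $h$. For $a\le b_1\le b_2\le1$, Lemma 4.1 gives

$$\mathbb EU_t(a)\le Ca^{1-\varepsilon},\qquad\mathbb EU_t(a;b_1,b_2)\le Ca^{1-\varepsilon}(b_1/b_2)^\kappa.\tag{4.2}$$

Let $h$ be admissible, and let $X=(x,y)$ have height $G_0\in(0,a]$. Choose $q$ with $|q-\nabla\psi(x)|\le4\delta$, and a frame whose last axis is $(-q,1)/H(q)$. By (3.4),

$$G_u\le a+H(q)Y_u+63\delta\,\Xi_u\qquad\text{for }u\le t\wedge\tau(1).$$

Thus, if $b\le1$ and $\tau(b)\le t$, survival until $\tau(b)$ implies $\mathcal A(a,b)$. On survival we also have

$$|v_0(X+W_t)|\le C\int_0^1\mathbf 1\{a\vee\Xi_t\ge b\}\,db.$$

It follows that

$$|v_+(t,X)|\le CU_t(a).\tag{4.3}$$

If $t\ge b_2^2$, then $\Xi_t\ge b_2$, and in the same way

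$$E_W\big[|v_0(X+W_t)|;\ \text{survival until }t,\ \mathcal N(b_1,b_2)\big]\le CU_t(a;b_1,b_2).\tag{4.4}$$

### 4.2. The flux estimate

Let $\varphi$ be the density of $\sum_{j\ge1}2^{-j}\xi_j$, where the $\xi_j$ are independent and uniform in the unit ball of $\mathbb R^n$. It is smooth, even and supported in that ball. Put $\varphi_r=r^{-n}\varphi(\cdot/r)$. Then $\varphi_{2r}$ is the convolution of $\varphi_r$ with the uniform law on $B(0,r)$. For $I\in\mathcal I_r$ define

$$\lambda_I=\Lambda_I*\varphi_r,\qquad o_I=\sup_{|e|\le\bar r}\|\lambda_I(\cdot+e)-\lambda_I\|.$$

**Proposition 4.2.** *There are functionals $\mathcal E_I$ of $z$ such that, for small $T_*$,*

$$\sum_{I\in\mathcal I_r,\ I\subset[0,1]}\mathcal E_I\le r^\alpha\qquad\text{whenever }r^2\le T_*.\tag{4.5}$$

*For every front admissible on $[0,T]$ and every cell $J\subset[0,T]$,*

$$o_J\le\mathcal E_J,\qquad\|\lambda_J\|+\sum_{\text{cells }I\subset J}o_I\le|J|^\gamma.\tag{4.6}$$

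*Proof.* We treat $\Lambda^+$. The two phases are added at the end.

*Step I: test functions.* Fix $I=[s_1,s_2]\in\mathcal I_r$ and $x\in\mathbb R^n$. Let $\chi\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put

$$\Phi(x',y)=\varphi_r(x'-x)\,\chi\Big(\frac{y-h_{s_1}(x)}{C_1\bar r}\Big).$$

Let $F(w)$ be the right side of (1.3) with this $\Phi$ and with $w$ in place of $v_+$. Let $|e|\le\bar r$, $|q|\le L+1$ and $\bar e=(e,q\cdot e)$. By (3.2), for large $C_1$,

$$\lambda_I^+(x)=F(v_+),\qquad\lambda^+_I(x+e)=F\big(v_+(\cdot+\bar e)\big).$$

During $I$, the points of $\operatorname{supp}\Phi$ and their translates by $\bar e$ are within vertical distance $a:=C_2\bar r$ of the front. Let $m_I$ be the sum of the unit masses at $s_1,s_2$ and the uniform probability on $I$. Since $|\Phi|+r^2|\Delta\Phi|\le Cr^{-n}$,

$$|F(w)|\le C\int m_I(dt)\sup_{|x'-x|\le r}\int_{|y-h_{s_1}(x)|\le2C_1\bar r}|w(t,x',y)|\,dy.\tag{4.7}$$

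*Step II: flatness on good cells.* Put

$$a_0=r^{1+\theta},\qquad R=r^{1-\theta},\qquad\rho_1=r^{1-5\theta},\qquad\rho_2=r^{1-6\theta}.$$

Call $I\subset[r,T]$ *good* if at some $t'\in I$ there is a zigzag of size $\rho\in[\rho_1,\rho_2]$. In that case put $s_0=s_1-R^2$ and $f=S_{t'-2\rho^2,s_0}h_{t'-2\rho^2}$. For small $r$, Lemma 3.4 and (3.3) give $\|\nabla^2f\|\le1/\rho$ and $[f]\le3\delta$. With $q=\nabla f(x)$, define the moving plane

$$P_s(x')=f(x)+q\cdot(x'-x)+H(q)(z_s-z_{s_0}).$$

Admissibility and Lemma A.1(c) yield

$$|h_s(x')-P_s(x')|\le C\rho^{2\gamma_0}+C\bar R^2/\rho\le Cr^{1+2\theta}\quad\text{on }[s_0,s_2]\times B(x,2\bar R).\tag{4.8}$$

Let $\mathfrak d(s,X)$ be the signed distance from $X$ to this plane. Over the window in (4.8), points with $\mathfrak d\ge a_0$ belong to the upper phase. Points with $\mathfrak d\le a_0$ have height at most $(L+3)a_0$.

*Step III: mirror coupling.* Let $I$ be good, $t\in I$ and $X\in\operatorname{supp}\Phi$. Use the slope $q$ of Step II in $\bar e$, so that $\bar e$ is tangent to the plane. Choose a frame with first axis along $\bar e$ and last axis normal to the plane.

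Start particles at $X$ and $X+\bar e$. Let them be mirror images in the bisecting hyperplane until they meet, and equal afterwards. At time $u$ both have signed distance $y_0+Y_u$ from the plane, where $y_0=\mathfrak d(t,X)$. Put

$$\varsigma=\inf\{u:y_0+Y_u\le a_0\},\qquad\Gamma_t(y_0)=E_W\big[U_{t-\varsigma}((L+3)a_0)\big].$$

Stop the particles at $\varsigma\wedge\tau(R)$. Before this time both are in the upper phase, so $v_+$ is a martingale along each of them. There are three cases.

- If $\varsigma\le\tau(R)$, we bound both values by (4.3).
- If $\tau(R)<\varsigma$ and the particles have met, the values cancel.
- If $\tau(R)<\varsigma$ and they have not met, then $\mathcal N(a,R)$ occurs for each particle, with the first axis reversed for the second one. We apply the Markov property and (4.4).

Therefore

$$|v_+(t,X+\bar e)-v_+(t,X)|\le C\Gamma_t(y_0)+CU_t(a;a,R).$$

If $I\subset[r,T]$ is not good, then $\mathcal N(\rho_1,\rho_2)$ holds at every $t\in I$, and (4.4) bounds both values by $CU_t(a;\rho_1,\rho_2)$. If $I\subset[0,r]$, we use (4.3). In these two cases we take $q=0$ in $\bar e$.

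In every case, (4.7) shows that the contribution of the upper phase to $o_I$ is at most

$$\mathcal E^+_I:=C\int\Big(aU_t(a;a,R)+aU_t(a;\rho_1,\rho_2)+\int_{-2a}^{2a}\Gamma_t(y_0)\,dy_0+\mathbf 1_{\{t\le r\}}\,aU_t(a)\Big)m_I(dt).$$

This quantity does not depend on the front. For deterministic $y_0$, the time $\varsigma$ is a stopping time of $(W,\hat z)$. The strong Markov property and (4.2) then give $\mathbb E\Gamma_t(y_0)\le Ca_0^{1-\varepsilon}$. With $\mathcal E_I=\mathcal E_I^++\mathcal E_I^-$, we obtain from (4.2)

$$\mathbb E\sum_{I\in\mathcal I_r,\ I\subset[0,1]}\mathcal E_I\le Cr^{\kappa\theta-4\varepsilon}+Cr^{1-3\varepsilon}\le Cr^{2\alpha}.$$

Markov's inequality and the Borel–Cantelli lemma prove (4.5).

*Step IV: a localized bound.* Let $J=[s,s+\varrho^2]$ be a cell, $r\le\varrho$, and $m=\sum m_I$, summed over the cells $I\subset J$ of size $r$. For $t\in J$, stop the particle at $\tau(\sqrt{t-s})$. Its height is then at most $a+C\varrho$. By Lemma 3.1, points of height at most $a$ satisfy

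$$|v_+(t,X)|\le CK\varrho^\beta r^{-\varepsilon}\,\Theta_t(a,\sqrt{t-s}).$$

We estimate $Z_J=\int\Theta_t(a,\sqrt{t-s})\,m(dt)$ by Kac's moment argument. If $s=t_0\le t_1\le\dots\le t_p$, then

$$\Theta_{t_i}(a,\sqrt{t_i-s})\le\Theta_{t_i}(a,\sqrt{t_i-t_{i-1}}).$$

The right side depends only on the increments of $z$ in $[t_{i-1},t_i]$, so these upper bounds are independent. Lemma 4.1 gives

$$\mathbb EZ_J^p\le p!\,\Big(C\sum_{1\le j\le\varrho^2/r^2}r^{-\varepsilon}j^{-(1-\varepsilon)/2}\Big)^p\le p!\,\big(Cr^{-2\varepsilon}\varrho/r\big)^p.$$

For given $r$ there are at most $2r^{-2}$ cells $J\subset[0,1]$ to consider. Take $p>3/\varepsilon$ and apply the Borel–Cantelli lemma. Almost surely, for all small $r$ and all these $J$, we have $Z_J\le r^{-3\varepsilon}\varrho/r$. Now use (4.7), add the two phases, and absorb $CK$ into a factor $r^{-\varepsilon}$. The result is

$$\sum_{I\in\mathcal I_r,\ I\subset J}\|\lambda_I\|\le|J|^{(1+\beta)/2}r^{-6\varepsilon}.\tag{4.9}$$

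For $r^\alpha\ge|J|$ we use (4.9) and $o_I\le2\|\lambda_I\|$. For smaller $r$ we use (4.5). Summing over $r$ gives

$$\|\lambda_J\|+\sum_{I\subset J}o_I\le C|J|^{(1+\beta)/2-6\varepsilon/\alpha}+C|J|.$$

Both exponents exceed $\gamma$, so (4.6) holds for small $T_*$. ∎

## 5. Construction and uniqueness of solutions

We first record two consequences of Proposition 4.2 for admissible fronts. Both are dyadic sewing arguments, as in [14].

For $r^2<|J|$, the functions $\Lambda_J*\varphi_{2r}$ and $\Lambda_J*\varphi_r$ differ by at most the sum of $o_I$ over the cells $I\subset J$ of size $r$. Hence $\Lambda_J$ is a continuous function, and

$$\|\Lambda_J\|\le|J|^\gamma,\qquad\sum_{J\in\mathcal I_r,\ J\subset[0,T]}\|\Lambda_J-\lambda_J\|\le Cr^\alpha.\tag{5.1}$$

Up to its endpoints, every interval is a union of non-overlapping cells with at most six of each size. Moreover, (1.3) is continuous in $s$ and $t$. Thus $\|\Lambda_I\|\le C|I|^\gamma$ for all intervals, and condition 2 of Definition 1.1 holds.

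For a family $g$ of Lipschitz functions and a cell $J=[s,t]$, put $\mathcal R_J(g)=g_t-S_Jg_s-\lambda_J$. Then

$$\|\mathcal R_J(g)\|\le\sum_{I\in\mathcal I_r,\ I\subset J}\|\mathcal R_I(g)\|+4\sum_{I\subsetneq J}o_I\qquad\text{for }r^2\le|J|.\tag{5.2}$$

To see this, split $J$ into its four children $I$. By (A.2), moving the term $\lambda_I$ past the flow of a later child costs at most $o_I$, and there are at most three later children. In addition, $\|\lambda_J-\sum\lambda_I\|\le\sum o_I$. This proves the inequality for one generation, and iteration gives (5.2).

Finally, since $S$ is a contraction, $\|h_t-S_{s,t}h_s\|$ is a subadditive function of the interval $[s,t]$.

### 5.1. Proof of Theorem 1.3

*Step I: the scheme.* Take $T_*$ to be a power of $4$. Fix a large $N$, and put $t_j=j4^{-N}$, $I_j=[t_j,t_{j+1}]$ and $\lambda_{I_{-1}}=0$.

Suppose $h=h^N$ has been defined on $[0,t_j]$. Then (3.1) and (1.3) determine $\lambda_{I_{j-1}}$, which is bounded and Lipschitz. On $I_j$, let $h$ be the solution given by Lemma A.4 of

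$$dh=4^N\lambda_{I_{j-1}}\,dt+H(\nabla h)\circ dz.$$

This defines $h^N$ on $[0,1]$, adapted to the filtration of $B$.

*Step II: admissibility.* Assume that $h$ is admissible on $[0,t_j]$, where $t_j<T_*$. For $i\le j$ put $g_{t_i}=h_{t_i}+\lambda_{I_{i-1}}$. Lemma A.4 and (A.2) give $\|\mathcal R_{I_i}(g)\|\le2o_{I_{i-1}}$ for $i<j$. By (5.2) and Proposition 4.2, for cells $J\subset[0,t_j]$ of size $r\ge2^{-N}$,

$$\|\mathcal R_J(g)\|\le8|J|^\gamma,\qquad\sum_{J\in\mathcal I_r,\ J\subset[0,t_j]}\|\mathcal R_J(g)\|\le Cr^\alpha.\tag{5.3}$$

We also have $\|g_{t_i}-h_{t_i}\|\le4^{-N\gamma}$. Hence $\|h_t-S_Jh_s\|\le11|J|^\gamma$ for these cells $J=[s,t]$.

If $s\le t$ lie in one $I_i$ with $i\le j$, then Lemma A.4 gives

$$\|h_t-S_{s,t}h_s\|\le(t-s)4^{N(1-\gamma)}\le(t-s)^\gamma.$$

By subadditivity, with an absolute constant $C$ and for small $T_*$,

$$\|h_t-S_{s,t}h_s\|\le C(t-s)^\gamma\le\tfrac12(t-s)^{\gamma_0}\qquad\text{on }[0,t_{j+1}].\tag{5.4}$$

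By induction, $h^N$ is admissible on $[0,T_*]$, and (5.3) and (5.4) hold there.

*Step III: the limit.* By (3.2) the sequence $h^N$ is relatively compact for locally uniform convergence. Let $h$ be any limit point. By Lemma A.3, $S_{s,t}h^N_s\to S_{s,t}h_s$ pointwise along the subsequence. Thus $h$ is admissible and satisfies (1.5).

By Lemma 3.1 and interior estimates, the temperatures $v^N$ are locally equicontinuous. They therefore converge to the temperature of $h$, and each $\lambda_J^N$ converges pointwise to $\lambda_J$. Passing to the limit in (5.3) gives $\sum_{J\in\mathcal I_r}\|\mathcal R_J(h)\|\le Cr^\alpha$. Together with (5.1), this proves (1.4) with the stated rate.

*Step IV: regularity.* The slope bound is Lemma 3.3. For fixed $t$, the ergodic theorem for Brownian scaling shows that the set of $k$ with a zigzag of size $2^{-k}$ at $t$ has a positive asymptotic density. By Fubini's theorem the following holds almost surely for almost every $t$: for all small $|e|$ there is a zigzag at $t$ of size $\rho\in[|e|^{1-5\theta},|e|^{1-6\theta}]$. Lemma 3.4 and admissibility then give

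$$\|h_t(\cdot+e)+h_t(\cdot-e)-2h_t\|\le C\rho^{2\gamma_0}+|e|^2/\rho\le C|e|^{1+2\theta}.$$

So $\nabla h_t$ is Hölder continuous with exponent $2\theta\ge\alpha$.

*Step V: adaptedness.* Regard $h^N$, restricted to rational points, as an element of a countable product of copies of $[-\infty,\infty]$. This is a compact metric space. Let $(B,h)$ be a subsequential limit in law of $(B,h^N)$. The independence of the future increments of $B$ from the past of the pair passes to the limit.

Since the first marginal is fixed, the convergence is stable [16]. That is, $\mathbb EF(B,h^N)\to\mathbb EF(B,h)$ for every bounded $F$ that is measurable in its first variable and continuous in its second. Take $F(B,g)=\inf_{N\ge N_0}\operatorname{dist}(g,h^N(B))$ for each $N_0$. It follows that $h$ is almost surely a limit point of the sequence $h^N(B)$. By Step III it is a solution on $[0,T_*]$. ∎

### 5.2. Proof of Theorem 1.4

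*Step I.* Every solution satisfying (1.5) on $[0,T]$ is admissible there. Indeed, let $[0,T']$ be its maximal interval of admissibility. By (1.4), (5.1) and (5.2), we have $\|\mathcal R_J(h)\|\le4|J|^\gamma$ for cells $J\subset[0,T']$. Hence (5.4) holds on $[0,T']$. If $T'<T$, then (1.5) and subadditivity extend admissibility beyond $T'$, a contradiction.

*Step II.* Let $h^1,h^2$ be two such solutions. Fix $r$, put $t_j=jr^2$, and define

$$M_j=\max_{i\le j}\ \sup_x\ \big(h^1_{t_i}(x)-h^2_{t_i}(x)\big),\qquad\text{so that }M_0=0.$$

Let $I=[t_j,t_{j+1}]\subset[0,T]$, and suppose that $(h^1-h^2)(t_{j+1},x)>M_j$. We claim that

$$\lambda^1_I(x)-\lambda^2_I(x)\le C\mathcal E_I.\tag{5.5}$$

Translate the second solution upwards by $M_j+2r^{2\gamma_0}$ and call the result $(\tilde h,\tilde v)$. Its flux is unchanged. By admissibility, $h^1\le\tilde h$ on $[0,t_{j+1}]$. At $(t_{j+1},x)$ the two fronts are at most $2r^{2\gamma_0}$ apart.

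Since $v_0$ is nondecreasing in $y$, formula (3.1) gives $v^1_\pm-\tilde v_\pm\ge0$. We treat $w=v^1_+-\tilde v_+$; the lower phase is handled in the same way. In the notation of the proof of Proposition 4.2, with $C_1$ large enough for both fronts, we must show $F(w)\le C\mathcal E_I$. If $I$ is not good, this follows from (4.7) and the bounds on each temperature used there.

Let $I$ be good. Each front satisfies (4.8) with its own plane. At time $t_{j+1}$, the difference of these planes is an affine function that is at least $-Cr^{1+2\theta}$ on $B(x,\bar R)$ and at most $Cr^{1+2\theta}$ at $x$. Their slopes therefore differ by at most $Cr^{1+2\theta}/\bar R$. Since $z$ oscillates by at most $2\bar R$ in the window, both fronts satisfy (4.8) with the same plane.

Let $Q=[s_0,t_{j+1}]\times B(x,\bar R)\times\mathbb R$. In $Q\cap\{\mathfrak d>a_0\}$ the function $w$ solves the heat equation. For a particle started at $(t,X)\in Q$, put

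$$w_0(t,X)=E_W\big[w\text{ at the exit from }Q;\ \text{the exit occurs before }\varsigma\big].$$

Then $w_0$ is nonnegative, solves the heat equation where $\mathfrak d>a_0$, and vanishes elsewhere. By the survival estimate in Lemma 3.1 it is continuous across $\{\mathfrak d=a_0\}$ inside $Q$. It is therefore a subsolution, and $\Phi\ge0$ gives $F(w_0)\le0$.

By (4.3), we have $0\le w-w_0\le C\Gamma_t(\mathfrak d(t,X))$. So (4.7) gives $|F(w-w_0)|\le C\mathcal E_I$. This proves (5.5).

*Step III.* Since $S_Ih^1_{t_j}\le S_Ih^2_{t_j}+M_j$, inequality (5.5) implies

$$M_{j+1}\le M_j+C\mathcal E_I+\|\mathcal R_I(h^1)\|+\|\mathcal R_I(h^2)\|.$$

Sum over $j$ and let $r\to0$. By (4.5), (1.4) and (5.1) we get $h^1\le h^2$, and equality follows by symmetry.

In particular, the whole sequence $h^N$ of Section 5.1 converges on $[0,T_*]$. Its limit is the restriction of the adapted process $\limsup_Nh^N$. ∎

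## 6. A comment on Definition 1.1

Condition (1.4) describes the equation through its local increments, as in Davie's approach to rough differential equations [5]. By the contraction property, it implies that $h$ is the limit of the splitting scheme which alternately applies $S_I$ and adds the exact flux $\Lambda_I$. Thus $h_0$, $z$ and $\Lambda$ determine $h$, and no defect term is allowed in the Stefan condition.

For $\sigma=0$, condition (1.4) is the usual weak form of the Stefan condition, as the proof of Proposition 2.1 shows. For data independent of $x$, it reduces to $h_t=h_0+\Lambda_{[0,t]}+\sigma B_t$. This is the Dirichlet counterpart of the interface equation in [26]. Because of the singularity found in [20], one should not expect to write $d\Lambda$ as a normal derivative times $dt$, even in this case.

## Appendix A. The eikonal flow

This material is mostly contained in [21, 23, 12]. For Lipschitz $f$ and $a\ge0$ put

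$$D_af(x)=\max_{|w|\le1}\Big(f(x+aw)+a\sqrt{1-|w|^2}\Big),\qquad D_{-a}f=-D_a(-f).$$

These operators dilate and erode the subgraph of $f$ by a ball of radius $a$. Steps of the same sign add up, and $D_aD_{-a}\le\mathrm{Id}\le D_{-a}D_a$. Hence $D_aD_b\le D_{a+b}\le D_bD_a$ for $a\ge0$ and $b\in\mathbb R$.

For piecewise linear $z$, let $S^z_{s,t}$ be the composition of the operators $D$ along the increments of $z$. If $\rho=c+z'-z$ is nonnegative on $[s,t]$, induction over the linear pieces gives

$$D_{\rho_t}S^z_{s,t}\le S^{z'}_{s,t}D_{\rho_s}.\tag{A.1}$$

In particular, $\|S^z_{s,t}f-S^{z'}_{s,t}f\|\le2(1+\operatorname{Lip}f)\|z-z'\|$. So $S^z$ and (A.1) extend to continuous paths. This extension is the pathwise viscosity solution operator.

**Lemma A.1.**

(a) *$S$ is a flow, preserves order, and commutes with translations and with the addition of constants. It is a contraction in $\|\cdot\|$ and does not increase Lipschitz constants.*

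(b) *If $z$ stays between $z_s$ and $z_t$ on $[s,t]$, then $S_{s,t}=D_{z_t-z_s}$.*

(c) *If $l$ is affine with slope $q$ and $\omega=\operatorname{osc}_{[s,t]}z$, then*
$$|S_{s,t}f(x)-l(x)-H(q)(z_t-z_s)|\le\sup_{|x'-x|\le3\omega}|f(x')-l(x')|.$$

*Proof.* Part (a) is inherited from $D_a$. For (b), assume $z_s\le z_t$. Apply (A.1) with one constant path, once with $\rho=z-z_s$ and once with $\rho=z_t-z$. The other case is symmetric.

In the same way, (A.1) gives

$$D_{\omega+z_t-z_s}D_{-\omega}\le S_{s,t}\le D_{-\omega+z_t-z_s}D_\omega.$$

Both outer operators have range of dependence at most $3\omega$ and map $l$ to $l+H(q)(z_t-z_s)$. This proves (c). ∎

**Lemma A.2.** *Let $f$ be Lipschitz.*

(a) *If $\operatorname{Lip}f\le L+1$ and $a>0$, then $D_af$ is semiconvex and $D_{-a}f$ is semiconcave, with constant $(L+2)^3/a$.*

(b) *If $f$ is semiconvex with constant $1/b$ and $|a|<b$, then $D_af$ is semiconvex with constant $1/(b-|a|)$. The same holds for semiconcavity.*

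(c) *If $\|\nabla^2f\|\le1/b$ and $\operatorname{osc}_{[s,t]}z\le b/2$, then $S_{s,t}f=D_{z_t-z_s}f$.*

*Proof.* At every point, $D_af$ is touched from below by a spherical cap of radius $a$ whose slope there is at most $L+1$. This gives (a).

A dilation is a supremum of translates, so it preserves semiconvexity. For an erosion by $a<b$, the function

$$f(x')-\sqrt{a^2-|x-x'|^2}+\frac{|x|^2}{2(b-a)}$$

is jointly convex, because $|x'|^2/b\le|x-x'|^2/a+|x|^2/(b-a)$. Its minimum over $x'$ is then convex. This gives (b).

If $g$ is semiconvex with constant $1/c$, a cap of radius $c$ touches it from below at every point, so $D_cD_{-c}g=g$. The symmetric statement holds for semiconcave $g$. Combined with (b), these identities show that $D_{a'-a}D_af=D_{a'}f$ for $|a|,|a'|\le b/2$. This proves (c) for piecewise linear paths, and hence for all paths. ∎

**Lemma A.3.** *Let $z=\sigma B$ with $\sigma>0$, and let $\varepsilon\in(0,1)$. Almost surely, every interval $I\subset[0,1]$ of sufficiently small length $r^2$ satisfies $r^{1+\varepsilon}\le\operatorname{osc}_Iz\le\bar r$ and*

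$$S_If(x)-S_Ig(x)\le\sup_{|x'-x|\le\bar r}(f-g)(x')$$

*for all Lipschitz $f,g$. In particular,*

$$\|S_I(f+\lambda)-S_If-\lambda\|\le\sup_{|e|\le\bar r}\|\lambda(\cdot+e)-\lambda\|.\tag{A.2}$$

*Proof.* The oscillation bounds follow from the Gaussian tail and small ball estimates by the Borel–Cantelli lemma.

We use [12, Theorems 1.2 and 1.3]. They state that for a convex $1$-Lipschitz Hamiltonian, $S_If(x)$ depends only on the values of $f$ within distance $\ell(I)$ of $x$. Here $\ell(I)$ is the total variation of the polygon through the successive extrema of $z$ on $I$. For Brownian motion, $\ell([0,1])$ has all moments. The statement extends from bounded to Lipschitz data by truncation.

By scaling and the Borel–Cantelli lemma, $\ell(I)\le r^{1-\varepsilon/2}$ for all cells in $[0,1]$ of small size $r$. Decomposing an interval into cells gives the range $\bar r$ for all short intervals. Finally, let $c$ be the supremum in the statement. Then $f$ agrees with $\min(f,g+c)$ on the ball of radius $\bar r$ about $x$, and the inequality follows from Lemma A.1(a). ∎

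**Lemma A.4.** *Let $I=[t_0,t_0+r^2]$, let $f$ be Lipschitz, and let $\lambda$ be bounded and Lipschitz. The equation $dh=r^{-2}\lambda\,dt+H(\nabla h)\circ dz$ with $h_{t_0}=f$ has a nonanticipating solution, defined by splitting. It is Lipschitz in $x$ and satisfies*

$$\|h_t-S_{s,t}h_s\|\le(t-s)r^{-2}\|\lambda\|.$$

*If $r$ is as small as in Lemma A.3, then also*

$$\|h_{t_0+r^2}-S_If-\lambda\|\le\sup_{|e|\le\bar r}\|\lambda(\cdot+e)-\lambda\|.$$

*Proof.* Divide $I$ into $2^m$ equal parts, follow $S$, and add $2^{-m}\lambda$ at the end of each part. By (A.2), for large $m$ the approximations with $m$ and $m+1$ differ by at most

$$\operatorname{Lip}(\lambda)\,(2^{-m}r^2)^{(1-\varepsilon)/2}+2^{-m}\|\lambda\|.$$

They therefore converge uniformly. The first bound follows from the contraction property. For the second, use (A.2) to move each added term to the end of $I$, starting with the last one. ∎

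## References

[1] V. Barbu and G. Da Prato. The two phase stochastic Stefan problem. *Probab. Theory Related Fields* 124 (2002), 544–560.

[2] E. Bernardi and A. Lanconelli. Regularization by noise for Gevrey well-posedness of a weakly hyperbolic operator. arXiv:2603.05050.

[3] S. Choi, I. C. Kim and Y.-H. Kim. Existence for the supercooled Stefan problem in general dimensions. arXiv:2402.17154.

[4] R. Chu, I. Kim and S. Munoz. The supercooled Stefan problem: fractal freezing and the fine structure of maximal solutions. arXiv:2512.10138.

[5] A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. *Appl. Math. Res. Express* (2008).

[6] F. Delarue, S. Nadtochiy and M. Shkolnikov. Global solutions to the supercooled Stefan problem with blow-ups: regularity and uniqueness. *Probab. Math. Phys.* 3 (2022), 171–213.

[7] E. DiBenedetto and A. Friedman. The ill-posed Hele-Shaw model and the Stefan problem for supercooled water. *Trans. Amer. Math. Soc.* 282 (1984), 183–204.

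[8] M. Engelstein, I. Kim and S. Munoz. Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions. arXiv:2512.10136.

[9] F. Flandoli, M. Gubinelli and E. Priola. Well-posedness of the transport equation by stochastic perturbation. *Invent. Math.* 180 (2010), 1–53.

[10] A. Friedman. *Variational Principles and Free-Boundary Problems.* Wiley, 1982.

[11] P. Gassiat and B. Gess. Regularization by noise for stochastic Hamilton–Jacobi equations. *Probab. Theory Related Fields* 173 (2019), 1063–1098.

[12] P. Gassiat, B. Gess, P.-L. Lions and P. E. Souganidis. Speed of propagation for Hamilton–Jacobi equations with multiplicative rough time dependence and convex Hamiltonians. *Probab. Theory Related Fields* 176 (2020), 421–448.

[13] M. Gerencsér. Boundary regularity of stochastic PDEs. *Ann. Probab.* 47 (2019), 804–834.

[14] M. Gubinelli. Controlling rough paths. *J. Funct. Anal.* 216 (2004), 86–140.

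[15] B. Hambly and J. Kalsi. Stefan problems for reflected SPDEs driven by space-time white noise. arXiv:1806.04739.

[16] J. Jacod and J. Mémin. Sur un type de convergence intermédiaire entre la convergence en loi et la convergence en probabilité. *Séminaire de Probabilités XV*, Springer, 1981.

[17] M. Keller-Ressel and M. S. Müller. A Stefan-type stochastic moving boundary problem. *Stoch. Partial Differ. Equ. Anal. Comput.* 4 (2016), 746–790.

[18] D. Kinderlehrer and L. Nirenberg. Regularity in free boundary problems. *Ann. Scuola Norm. Sup. Pisa* (4) 4 (1977), 373–391.

[19] N. V. Krylov. One more square root law for Brownian motion and its application to SPDEs. *Probab. Theory Related Fields* 127 (2003), 496–512.

[20] N. V. Krylov. On singularity as a function of time of a conditional distribution of an exit time. arXiv:1306.3934.

[21] J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. *Israel J. Math.* 55 (1986), 257–266.

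[22] S. Ledger and A. Søjmark. The supercooled Stefan problem with transport noise: weak solutions and blow-up. arXiv:2409.20421.

[23] P.-L. Lions and P. E. Souganidis. Fully nonlinear stochastic partial differential equations: non-smooth equations and applications. *C. R. Acad. Sci. Paris Sér. I* 327 (1998), 735–741.

[24] P.-L. Lions and P. E. Souganidis. New regularity results and long time behavior of pathwise (stochastic) Hamilton–Jacobi equations. arXiv:1909.05672.

[25] S. Luckhaus. Solutions for the two-phase Stefan problem with the Gibbs–Thomson law for the melting temperature. *European J. Appl. Math.* 1 (1990), 101–111.

[26] M. S. Müller. A stochastic Stefan-type problem under first-order boundary conditions. *Ann. Appl. Probab.* 28 (2018), 2335–2369.

[27] W. W. Mullins and R. F. Sekerka. Stability of a planar interface during solidification of a dilute binary alloy. *J. Appl. Phys.* 35 (1964), 444–451.

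[28] S. Nadtochiy, M. Shkolnikov and X. Zhang. Scaling limits of external multi-particle DLA on the plane and the supercooled Stefan problem. arXiv:2102.09040.
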